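\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title[Sharp inverse Littlewood--Offord theorems]{Sharp inverse theorems for bilinear, quadratic and higher degree Littlewood--Offord problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How concentrated can a polynomial in $n$ random signs be if it is far from factoring? For bilinear forms, we lower the threshold $n^{-1+\epsilon}$ in Costello's inverse theorem to $n^{-1}\exp(O(\log n/\log\log n))$, and show that this is optimal. We prove the same bound for quadratic polynomials far from a product of linear forms, which settles the quadratic case of a conjecture of Costello and is optimal over the reals. In every degree $d$, we show that a polynomial far from all sums of boundedly many products has concentration $O(n^{-d/2})$. This is again optimal, and proves a conjecture of Jin, Kwan, Sauermann and Wang.
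\end{abstract}
\maketitle

\section{Introduction: Beyond the Square Root Bound}

For a polynomial $f$ in $n$ variables and a uniformly random $\xi\in\{-1,1\}^n$, let
\[
\rho(f)=\sup_{z}\P(f(\xi)=z)
\]
be the \emph{concentration} of $f$. Sharpening a lemma of Littlewood and Offord \cite{LO}, Erd\H{o}s \cite{Erd} showed that a linear form with $b$ nonzero coefficients has concentration $O(b^{-1/2})$. The same bound is now known for a multilinear polynomial of degree $d$ with $bn^{d-1}$ nonzero coefficients of top degree. After earlier work in \cite{CTV,Cos,MNV}, this was proved for $d=2$ by Kwan and Sauermann \cite{KS}, and for all $d$ by an argument of GPT-6 Pro presented by Grebennikov \cite{Gre}.

Polynomials with a linear factor attain this bound. A polynomial with random small integer coefficients, however, spreads over about $n^{d/2}$ values. This suggests the following problem.

\begin{question}
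If $f$ has degree $d$ and $\rho(f)$ is much larger than $n^{-d/2}$, what algebraic structure must $f$ have?
\end{question}

Costello \cite{Cos} gave an answer for bilinear forms. Here and below, $x$ and $y$ in an expression $x^TAy$ are independent vectors of random signs.

\begin{theorem}[Costello]\label{thm:costello}
Fix $\epsilon>0$ and let $r$ be large. Suppose that each row of $A$ has at least $r$ nonzero entries, and that $\P(x^TAy=\varphi(y))\ge r^{-1+\epsilon}$ for some function $\varphi$. Then $A$ has rank at most one after the deletion of $O_\epsilon(r/\log^6r)$ rows and columns.
\end{theorem}

He also proposed a general answer \cite[Conjecture 3]{Cos}, which we state in the following form. The \emph{distance} between two polynomials is the number of coefficients in which they differ.

\begin{conjecture}[Costello]\label{conj:costello}
If $f$ has degree $d$ and is at distance at least $bn^{d-1}$ from every polynomial that factors, then $\rho(f)=O_{d,\epsilon}(b^{-d/2+\epsilon})$.
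\end{conjecture}

Kwan, Sah and Sawhney disproved this for $d\ge3$ using a difference of two products of linear forms (see the appendix of \cite{JKSW}). Jin, Kwan, Sauermann and Wang \cite[Section 1.1]{JKSW} then conjectured that, for $b$ of order $n$, the bound $n^{-d/2+\epsilon}$ does hold when $f$ is far from every sum of $k(d)$ products. This was open even for $d=2$.

The quadratic case of Conjecture \ref{conj:costello} has also remained open. For $b$ of order $n$, the best bound over $\C$ was $n^{-13/24+\epsilon}$ \cite{JKSW}. The same paper gives $n^{-1+2/k}$ for quadratics far from all forms of rank less than $2k^2$, and $n^{-1+\epsilon}$ for multilinear forms far from factoring. Grebennikov and Kwan \cite{GK} obtained $b^{-1+\epsilon}$ over $\C$ when $d\ne3$ and $f$ is a function of boundedly many linear forms. Other inverse theorems for quadratics appear in \cite{Ngu,KS20}.

\section{Statement of Main Results}

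For $b\ge16$ we write
\[
\Lambda(b)=\exp(\log b/\log\log b).
\]
The largest number of divisors of an integer up to $b$ lies between two fixed positive powers of $\Lambda(b)$. Our first result shows that this function governs Theorem \ref{thm:costello}.

\begin{theorem}\label{thm:bi}
There is an absolute constant $C$ with the following property. Suppose that each row of a complex matrix $A$ has at least $r\ge16$ nonzero entries, and that
\[
\P(x^TAy=\varphi(y))>\Lambda(r)^C/r
\]
for some function $\varphi$. Then $A$ has rank at most one after the deletion of at most $r/\Lambda(r)$ rows and $r/\Lambda(r)$ columns.
\end{theorem}

\begin{remark}
Only the value of $C$ can be improved in the threshold. Let $4\mid n$, choose an integer $a\in[\sqrt n/2,\sqrt n]$ whose number of divisors $\tau(a)$ is $\Lambda(n)^{\Omega(1)}$, and take
\[
x^TAy=\Big(\sum x_i\Big)\Big(\sum y_i\Big)+4a\sum x_iy_i .
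\]
Every principal $2\times2$ submatrix of $A$ is nonsingular. By Stirling's formula, the three sums equal $(4s,4t,4z)$ with probability $\Omega(n^{-3/2})$ whenever $|s|,|t|,|z|\le a$. The equation $st+az=0$ has $\sum_{s\le a}\gcd(s,a)\ge\tau(a)\phi(a)$ solutions with $1\le s,t\le a$. Hence $\P(x^TAy=0)\ge\Lambda(n)^{\Omega(1)}/n$.
\end{remark}

If the exceptional positions may vary from row to row, a single logarithm is enough.

\begin{theorem}\label{thm:log}
There is an absolute constant $C$ with the following property. If $b\ge2$ is an integer and $\P(x^TAy=\varphi(y))>C(\log b)/b$, then there is a vector $v$ such that all but $2b$ rows of $A$ agree with a multiple of $v$ outside $2b+2$ positions.
\end{theorem}

\begin{remark}\label{rem:log}
The logarithm is needed. If $L_1,\dots,L_4$ are sums over disjoint sets of $2n$ variables, then $L_1L_2-L_3L_4$ vanishes with probability of order $(\log n)/n$.
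\end{remark}

We next prove the quadratic case of Conjecture \ref{conj:costello}, for all $b$. From now on $\F$ is either $\R$ or $\C$.

\begin{theorem}\label{thm:quad}
Let $f\in\F[x_1,\dots,x_n]$ have degree at most $2$, and suppose that $f$ is at distance at least $bn$ from every product of two linear forms over $\F$, where $b\ge16$. Then $\rho(f)\le\Lambda(b)^C/b$ for an absolute constant $C$.
\end{theorem}

\begin{remark}
Over $\R$ this is optimal apart from $C$. The form $L_1^2+L_2^2$ has concentration $\Lambda(n)^{\Omega(1)}/n$, since some integer below $n$ has $\Lambda(n)^{\Omega(1)}$ representations as a sum of two squares. Consider a form of rank at most two with the same cross terms on three variables from each $L_i$. Vanishing of the $3\times3$ minors forces it to have the same square terms there, so it is not a real product. The distance is therefore $\Omega(n^2)$. Over $\C$, Remark \ref{rem:log} shows that $\Lambda(b)^C$ cannot be replaced by $o(\log b)$.
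\end{remark}

Finally, we prove the conjecture of Jin, Kwan, Sauermann and Wang, for all $b$ and with no $\epsilon$.

\begin{theorem}\label{thm:high}
For every $d\ge2$ there are $k$ and $C$ with the following property. Let $f\in\F[x_1,\dots,x_n]$ have degree at most $d$. Suppose that $f$ is at distance at least $bn^{d-1}$ from every polynomial $g_1h_1+\dots+g_kh_k$, where $g_i,h_i$ are forms over $\F$ of positive degrees adding up to $d$. Then $\rho(f)\le Cb^{-d/2}$.
\end{theorem}

The order of this bound is optimal (Remark \ref{rem:sharp}).

Section \ref{sec:bias} collects some common tools, and the three sections after it treat bilinear forms, quadratics and general degree. The last section describes what remains open. We write $X\ll Y$ for $X=O(Y)$, and $c,C$ for positive constants that may change from line to line. We always assume that $r$ or $b$ is large, since otherwise the theorems hold by enlarging $C$.

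\section{The Bias of an Array}\label{sec:bias}

Let $e(\alpha)=e^{2\pi i\alpha}$, let $\|\alpha\|$ be the distance from $\alpha$ to $\Z$, and put $\omega(\alpha)=1-\cos2\pi\alpha$. Then $8\|\alpha\|^2\le\omega(\alpha)\le20\|\alpha\|^2$, and for integers $q$,
\begin{equation}\label{eq:omega}
\omega(q\alpha)\le q^2\omega(\alpha),\qquad \omega(\alpha-\alpha')\le2\omega(\alpha)+2\omega(\alpha').
\end{equation}
Let $Y(\lambda)$ be the difference of two independent Poisson variables of mean $\lambda/2$, so that $\E e(\alpha Y(\lambda))=\exp(-\lambda\omega(\alpha))$. For $\lambda\ge1$,
\begin{equation}\label{eq:pmf}
\P(Y(\lambda)=t)\ll\lambda^{-1/2}(1+|t|/\sqrt\lambda)^{-4}.
\end{equation}
Indeed, Fourier inversion gives the first factor. For the second, write $Y(\lambda)$ as a sum of two copies of $Y(\lambda/2)$, one of which must be at least $|t|/2$ in size, and use the fourth moment.

We identify an array $T$ indexed by $X_1\times\dots\times X_d$ with the multilinear form it defines.

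\begin{definition}
If $T$ has entries in $\R/\Z$ and $\lambda=(\lambda_1,\dots,\lambda_d)$, the \textbf{bias} of $T$ is $\psi_\lambda(T)=\E e(T(Y_1,\dots,Y_d))$. Here all coordinates are independent, and those of $Y_j\in\Z^{X_j}$ are copies of $Y(\lambda_j)$. A single number $\lambda$ stands for $(\lambda,\dots,\lambda)$.
\end{definition}

Averaging over $Y_j$ first gives, for each $j$,
\begin{equation}\label{eq:star}
\psi_\lambda(T)=\E\exp\Big(-\lambda_j\sum_{i\in X_j}\omega\big(T(Y_1,\dots,Y_{j-1},e_i,Y_{j+1},\dots,Y_d)\big)\Big).
\end{equation}
Part (c) below is an analogue of Lovett's subadditivity of analytic rank \cite{Lov}.

\begin{lemma}\label{lem:bias}
\textup{(a)} The bias lies in $(0,1]$. It does not decrease when some $\lambda_j$ is lowered or $T$ is replaced by a subarray.

\textup{(b)} If $q_1,\dots,q_d$ are positive integers and $\lambda_j'=\lambda_j/q_j^2$, then $\psi_\lambda(T)\le\psi_{\lambda'}(q_1\cdots q_dT)$.

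\textup{(c)} $\psi_{2\lambda}(T)\psi_{2\lambda}(T')\le\psi_\lambda(T-T')$.
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \eqref{eq:star} and \eqref{eq:omega}, one direction at a time. For (c), start with $\E e(T(Y_1,\dots,Y_d)-T'(Y_1,\dots,Y_d))$. For $j=1,\dots,d$ in turn, replace the shared vector $Y_j$ by two independent vectors of parameter $2\lambda_j$, one for $T$ and one for $T'$. Given all the other vectors, this changes $\exp(-\lambda_j\sum\omega(\alpha_i-\alpha_i'))$ into $\exp(-2\lambda_j\sum(\omega(\alpha_i)+\omega(\alpha_i')))$, which is no larger.
\end{proof}

\begin{definition}
A \textbf{$b$-tree} of order $m$ in $T$ consists of $b$ disjoint $m$-tuples from $X_1$, for each of these $b$ disjoint $m$-tuples from $X_2$, and so on down to $X_d$. The $b^d$ subarrays of size $m\times\dots\times m$ selected by its branches are its \textbf{leaves}.
\end{definition}

If a proportion $\kappa$ of the leaves are marked, there is a $\lceil\kappa b/d\rceil$-tree with only marked leaves. To see this, keep the marked leaves and work upwards, discarding every node with fewer than $\kappa b/d$ surviving children. Each level loses less than a $\kappa/d$ share of all leaves, so the root survives. We call this \emph{pruning}.

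The next lemma iterates a device of Hal\'asz \cite{Hal}.

\begin{lemma}\label{lem:tree}
For any $b$-tree in $T$, the bias $\psi_{1/4}(T)$ is at most the geometric mean of $\psi_{b/4}(M)$ over the leaves $M$.
\end{lemma}

\begin{proof}
In \eqref{eq:star} with $j=1$, keep only the indices in the $b$ tuples and apply H\"older's inequality. This gives the geometric mean of the biases of $b$ subarrays, each with $\lambda_1=b/4$. Repeat in each of them for $j=2,\dots,d$.
\end{proof}

Given finitely many complex coefficients, let $\Gamma$ be the additive group they generate, and let $\theta:\Gamma\to\R/\Z$ be a Haar-random homomorphism. Then $\E_\theta e(\theta z)=1_{z=0}$ for $z\in\Gamma$, so
\[
\E_\theta\psi_\lambda(\theta T)=\P(T(Y_1,\dots,Y_d)=0).
\]
For integer coefficients we may take $\theta$ to be a uniform element of $\R/\Z$.

\begin{lemma}\label{lem:weyl}
Let $\xi_1,\dots,\xi_d$ be independent vectors of random signs, and $T$ a complex array.

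\textup{(a)} For any function $\varphi$, $\P(T(\xi_1,\dots,\xi_d)=\varphi(\xi_2,\dots,\xi_d))\le\E_\theta\psi_{1/4}(\theta T)$.

\textup{(b)} If $f$ is $T(\xi_1,\dots,\xi_d)$ plus monomials each of which omits some $\xi_j$, then $\rho(f)\le\E_\theta\psi_{1/4}(\theta T)^{2^{-d}}$.
\end{lemma}

\begin{proof}
The probability in (a) is at most the expectation of $\prod_i|\cos2\pi\theta T(e_i,\xi_2,\dots,\xi_d)|$. Since $|\cos2\pi\alpha|\le\exp(-\omega(2\alpha)/4)$, this is at most $\E e(\theta T(2Y_1,\xi_2,\dots,\xi_d))$, with $Y_1$ of parameter $1/4$. Averaging over $\xi_2$ first gives another product of cosines, so we may replace $\xi_2$ by $2Y_2$, and so on. Finally, $2^d\theta$ has the same law as $\theta$.

For (b), we have $\rho(f)\le\E_\theta|\E e(\theta f)|$. Applying Cauchy--Schwarz $d$ times, with independent copies $\xi_j'$, gives
\[
|\E e(\theta f)|^{2^d}\le\E e(\theta T(\xi_1-\xi_1',\dots,\xi_d-\xi_d')).
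\]
The same replacements now apply, because $\cos^2\le|\cos|$.
\end{proof}

A matrix with no tree of nonsingular leaves is close to having low rank.

\begin{lemma}\label{lem:rows}
Let $A$ be a matrix over $\F$, let $R,\Delta$ be positive integers, and put $t=R(\Delta+1)$. Then one of the following holds.
\begin{itemize}
\item There is a $\Delta$-tree of order $R$ in $A$ with nonsingular leaves, in which no leaf uses the same index for a row and a column.
\item There is a subspace of dimension less than $R$ such that all but $R\Delta$ rows agree with a vector of it outside $t$ positions.
\end{itemize}
\end{lemma}

\begin{proof}
Call a set of rows \emph{free} if every nontrivial combination of them has more than $t$ nonzero entries. Such rows stay independent after any $t$ columns are deleted. So $R$ free rows have $\Delta$ disjoint nonsingular minors avoiding any $R$ given columns, and $\Delta$ disjoint free $R$-sets give the tree. Otherwise, delete a maximal family of disjoint free $R$-sets. A maximal free set among the remaining rows has fewer than $R$ elements, and each remaining row agrees with a vector in its span outside $t$ positions.
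\end{proof}

We also use Finner's inequality \cite{Fin}: if $F_i\ge0$ are functions of independent variables, and each variable affects at most $D$ of them, then $\E\prod F_i\le\prod(\E F_i^D)^{1/D}$. Lastly, as in \cite{TV}, numbers $z_1,\dots,z_k$ are \emph{$N$-dissociated} if $\sum n_jz_j\ne0$ for all integers $|n_j|\le N$ that are not all zero.

\section{The Proofs of Theorems \ref{thm:bi} and \ref{thm:log}}

\subsection{The proof of Theorem \ref{thm:log}}
Suppose the conclusion fails. By Lemma \ref{lem:rows} with $R=2$, there is a $b$-tree of nonsingular $2\times2$ leaves. By Lemmas \ref{lem:weyl}(a) and \ref{lem:tree} and the AM--GM inequality, it suffices to bound $\P(Y_1^TMY_2=0)$ for one such leaf $M$, with parameter $\lambda=b/4$.

For primitive $u\in\Z^2$ let $p(u)$ be the probability that $Y_1$ is a nonzero multiple of $u$. By \eqref{eq:pmf},
\[
p(u)\ll\lambda^{-1/2}|u|^{-1}\min\{1,(\sqrt\lambda/|u|)^3\}.
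\]
If $Y_1^TMY_2=0$ and both vectors are nonzero, their directions determine each other. By Cauchy--Schwarz, the probability is therefore at most $O(1/\lambda)+\sum_up(u)^2\ll(\log\lambda)/\lambda$. \qed

\subsection{The proof of Theorem \ref{thm:bi}}
Put $s=\lfloor r/\Lambda(r)\rfloor$ and $\ell=\log s$. Assume that deleting $s$ rows and $s$ columns cannot leave rank at most one. We show that the probability in the theorem is at most $\Lambda(s)^{O(1)}/s$.

By Theorem \ref{thm:log} with $b=\lfloor s/\ell^3\rfloor$, we may assume that outside $2b$ rows we have $A=uv^T+H$, where each row of $H$ has at most $t=2b+2$ nonzero entries. Every $u_i$ is then nonzero, and $v$ has at least $s-t$ nonzero entries. View the nonzero entries of $H$ as a bipartite graph. Deleting the vertices of a maximal matching leaves rank at most one, so there is a matching with $m=\lceil s/2\rceil$ edges. Keep only its rows.

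At most $m/8$ columns now have degree above $D=8t$. Discard these and the rows matched to them. Keep the other matched columns, together with $m$ undiscarded columns on which $v_j\neq0$. We use $A,u,v,H$ for the restrictions to this submatrix, and $h_i\ne0$ for the matching entry in row $i$. By Lemmas \ref{lem:weyl}(a) and \ref{lem:bias}(a), it suffices to bound $\E_\theta\psi_{1/4}(\theta A)$.

Let $k=\lceil C\ell\rceil$. Suppose that there are $k$ columns with $1$-dissociated $v_j$, and $k$ rows not adjacent to them with $1$-dissociated $u_i$. Passing to this $k\times k$ submatrix gives the bound $\P((u\cdot Y_1)(v\cdot Y_2)=0)$. The law of $Y(1/4)$ is a mixture that gives positive weight to the uniform law on $\{0,1\}$. So this probability is at most $2(1-c)^k\le1/s$, and we are done.

Otherwise, after discarding at most $kD=o(s)$ more rows, one of $u,v$ has no $k$ entries that are $1$-dissociated. Suppose it is $u$; the other case is the same. All $u_i$ are then $\{-1,0,1\}$-combinations of fewer than $k$ numbers. With probability at least $1/2$, the sum $u\cdot Y_1$ therefore lies in a fixed set of size $(Cs)^k$. Its characteristic function is nonnegative, so its most likely value is $0$. By \eqref{eq:star}, for every $\theta$,
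\[
\psi_{1/4}(\theta uv^T)\ge\P(u\cdot Y_1=0)\ge e^{-O(\ell^2)}.
\]

Now fix $\theta$ with $\psi_{1/4}(\theta A)\ge1/s$. Lemma \ref{lem:bias}(c) gives $\psi_{1/8}(\theta H)\ge e^{-O(\ell^2)}$. On the other hand, \eqref{eq:star}, Finner's inequality and Lemma \ref{lem:bias}(a) give
\[
\psi_{1/8}(\theta H)\le\prod_i\psi_{(D/8,1/8)}(\theta h_i)^{1/D}\le\exp\Big(-c\sum_i\min\{1/D,\|\theta h_i\|^2\}\Big),
\]
where the last step uses $\P(Y(1/8)=1)>0$. There are at least $s/4$ rows, and $1/D\gg\ell^3/s$. So at least half of the rows have $\|\theta h_i\|^2\ll\ell^2/s$. With $\mu=s/\ell^2$, the average over $i$ of $\exp(-\mu\omega(\theta h_i))$ is therefore $\gg1$.

Each row of $A$ still has at least $s/4$ nonzero entries, so $A$ has an $\lfloor s/4\rfloor$-tree of nonzero entries. By Lemma \ref{lem:tree} and AM--GM, with $\lambda=\lfloor s/4\rfloor/4$,
\begin{align*}
\E_\theta\psi_{1/4}(\theta A)&\ll\frac1s+\max_{a,h\ne0}\E_\theta\,\psi_\lambda(\theta a)e^{-\mu\omega(\theta h)}\\
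&=\frac1s+\max_{a,h\neq0}\P(aY_1Y_2+hY_3=0).
\end{align*}
Here $Y_1,Y_2$ are copies of $Y(\lambda)$, and $Y_3$ is a copy of $Y(\mu)$. The case $Y_3=0$ contributes $O(\ell/s)$, and the case $\max(|Y_1|,|Y_2|)>s$ contributes $O(1/s)$. In the remaining case, fix $Y_3$. The divisor bound leaves $\Lambda(s)^{O(1)}$ choices of $(Y_1,Y_2)$, each of probability $O(1/s)$. \qed

\section{The Proof of Theorem \ref{thm:quad}}

The plan is to compare the cube with a box of bounded dimension and side about $\sqrt b$, where zeros of a quadratic can be counted. Forms of high rank are handled separately by a lemma that holds in all degrees.

For $f$ of degree at most $d$, let $T_f$ be the symmetric array whose entry at distinct indices $i_1,\dots,i_d$ is the coefficient of $x_{i_1}\cdots x_{i_d}$, and whose other entries are $0$. A tree in $T_f$ is \emph{proper} if the $d$ tuples along each branch are disjoint.

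\begin{definition}
A \textbf{certificate} is a nonzero homogeneous integer polynomial $P$ in the entries of a $d$-dimensional $m\times\dots\times m$ array with the following property. If $M$ is an integer array and $p$ is a prime not dividing $P(M)$, then
\[
\E e(M(z_1,\dots,z_d)/p)\le p^{-r_d},\qquad r_d=12d\,2^d,
\]
for independent uniform $z_j\in(\Z/p\Z)^m$.
\end{definition}

For $d=2$, the determinant of order $R:=r_2=96$ is a certificate.

\begin{lemma}\label{lem:cert}
Let $P$ be a certificate. If $T_f$ has a proper $b$-tree on all of whose leaves $P\neq0$, then $\rho(f)=O_P(b^{-d/2})$.
\end{lemma}

We defer the proof to Section \ref{sec:high}. For the rest of this section, put
\[
\ell=\log b,\qquad N=\lceil\exp(\ell^{3/4})\rceil ,
\]
so that factors $N^{O(1)}$ are harmless. The \emph{graph} of a polynomial joins $i\neq j$ when $x_ix_j$ has a nonzero coefficient. Theorem \ref{thm:quad} will follow from three lemmas.

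\begin{lemma}\label{lem:reduce}
Let $f$ be as in Theorem \ref{thm:quad}. Either $\rho(f)\le N^{O(1)}/b$, or there is a set $V$ of variables such that, for any fixed signs outside $V$, the restriction of $f$ to $\{-1,1\}^V$ equals
\[
Q(L(x))+h(x)+(\text{an affine function}),\qquad L(x)=\sum_{i\in V}x_ia_i .
\]
All coefficients lie in $\F$, we have $a_i\in\F^k$ with $k<2R$, and the following hold.
\begin{enumerate}
\item The quadratic form $Q$ is not a product of two linear forms over $\F$.
\item The set $V$ is a disjoint union of $M$ blocks, where $b/N^{O(1)}\le M\le b$, and the $a_i$ in each block form a basis of $\F^k$.
\item The quadratic form $h$ has no square terms. Its graph has maximum degree at most $M/N^3$ and has no edge inside a block.
\item The form $Q$ vanishes on a subspace $U$ such that $L(\{0,1\}^V)$ meets at most $\exp(O(\ell^{5/4}))$ cosets of $U$.
\end{enumerate}
\end{lemma}

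The second lemma lets us leave the cube.

\begin{lemma}\label{lem:leave}
Fix $k$. Let $K,M,N$ be integers with $K\ge8$, $N\ge(K\log M)^{100}$ and $B:=\lfloor\sqrt M/N^5\rfloor\ge1$, and let $N$ be large in terms of $k$. Let $V$ be a disjoint union of $M$ blocks of size $k$. Let $g$ be a real multilinear polynomial of degree at most $2$ whose graph has maximum degree at most $M/N^3$ and no edge inside a block.

Choose $x\in\{0,1\}^V$ uniformly. Independently, choose steps $v_1,\dots,v_K\in\Z^V$, each by picking a uniform block and giving its coordinates independent uniform values in $\{-B,\dots,B\}$, the other coordinates being $0$. Write $v_S=\sum_{l\in S}v_l$. Then
\[
\Big|\sum_{S\subseteq[K]}(-1)^{|S|}\,\E e(g(x+v_S))\Big|\le N^{-K/10}.
\]
\end{lemma}

The third is a standard kind of estimate, which we prove for completeness.

\begin{lemma}\label{lem:count}
Let $F\in\F[t_1,\dots,t_k]$ be quadratic, and suppose that its leading form is not a product of two linear forms over $\F$. For $B\ge16$, it has at most $\Lambda(B)^{O_k(1)}B^{k-2}$ integer zeros in $[-B,B]^k$.
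\end{lemma}

\subsection{The proof of Theorem \ref{thm:quad} from these lemmas}
Apply Lemma \ref{lem:reduce}, fix the signs outside $V$, and substitute $\xi_i=2x_i-1$. We must bound $\P(F(x)=0)$ for uniform $x\in\{0,1\}^V$, where $F=Q\circ L+h+(\text{affine})$. We regard this formula as defining $F$ on all of $\Z^V$.

For a coset $y+U$, let $\Phi_y$ be the indicator on $\Z^V$ of the conditions $L(x)\in y+U$ and $F(x)=0$. As $Q$ vanishes on $U$, it is affine on $y+U$. So $\Phi_y$ is the indicator of a system of affine equations together with one equation $h+(\text{affine})=0$. Averaging over one character for each equation expresses $\Phi_y$ as an average of functions $e(g)$, where each $g$ is multilinear and its graph is contained in that of $h$. By Lemma \ref{lem:leave} with $K=\lceil\ell^{2/3}\rceil$,
\[
\E\Phi_y(x)\le\sum_{S\ne\emptyset}\E\Phi_y(x+v_S)+\exp(-\ell^{17/12}/10).
\]
Summing over the cosets in (4), and using $5/4<17/12$, we obtain
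\[
\P(F(x)=0)\le2^K\max_{S\ne\emptyset}\P(F(x+v_S)=0)+1/b .
\]

Fix $l\in S$, and condition on $x$, on the other steps, and on the block $J$ of $v_l$. Since $h$ has no term inside $J$, the value $F(x+v_S)$ is a polynomial in the coordinates $(t_i)_{i\in J}$ of $v_l$ with leading form $Q(\sum t_ia_i)$. By (1), (2) and Lemma \ref{lem:count}, it vanishes with probability at most $\Lambda(b)^{O(1)}B^{-2}$. As $2^K\le N$ and $B^2\ge b/N^{O(1)}$, the theorem follows. \qed

\subsection{The proof of Lemma \ref{lem:reduce}}
Apply Lemma \ref{lem:rows} to $T_f$ with $\Delta=\lfloor b/N^{4R^2+4}\rfloor$. If there is a tree, Lemma \ref{lem:cert} gives $\rho(f)\ll1/\Delta$. Otherwise, outside $R\Delta$ indices we have $T_f=A_0+H$, where $A_0$ has rank less than $R$ and each row of $H$ has at most $t=R(\Delta+1)$ nonzero entries.

Write $\frac12x^TA_0x=Q(\sum x_ia_i)$ with the $a_i$ in a space of dimension less than $2R$. Let $h$ be $\frac12x^THx$ without its square terms. Square terms are constant on the cube, so every restriction of $f$ has the required shape. Any $m$ vertices span at most $tm$ edges of the graph of $h$. Also, $f$ is within distance $O(\Delta n)$ of $Q(\sum x_ia_i)$.

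\textbf{Step 1: Blocks.} As in \cite{KS,GK}, we first pass to a subspace. While it is possible to lower the dimension of the span of the $a_i$ by deleting at most $b/(8R)$ indices, do so. At most $b/4$ indices are deleted in all, and this changes at most $bn/4$ coefficients. Identify the final span with $\F^k$ and restrict $Q$ to it. The hypothesis on $f$ gives (1).

We can now greedily choose $M_0=\lfloor b/(16R^2)\rfloor$ disjoint bases. In their union, at most $M_0/2$ vertices have degree above $D=4kt$. Discard the bases containing these vertices.

From the bases that remain we build disjoint new bases containing no edge. While fewer than $M_0/(4k)$ have been built, at least $M_0/4$ old bases are untouched. Choose the vectors of the next one in turn, each from an untouched old basis containing no neighbor of the vectors already chosen. This rules out at most $k(D+1)<M_0/4$ bases, and any basis contains a vector outside a given proper subspace. We obtain $\gg b$ blocks. From now on, $M$ is the current number of blocks and $V$ is their union.

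\textbf{Step 2: The subspace $U$.} This step is modeled on the splitting into structured and disordered directions in \cite{GK}. Let $r=\lceil5\ell^{1/4}\rceil$. We build a space $W$ of linear forms on $\F^k$, starting from $W=0$.

Suppose there are a form $w\notin W$ and a set $S$ of at most $M/2$ indices such that no $r$ indices of $V\setminus S$ have $N$-dissociated values $w(a_i)$. Take a maximal $N$-dissociated sequence $z_1,z_2,\dots$ of these values. Each $i\in V\setminus S$ then satisfies
\[
q_iw(a_i)=\sum_jn_{ij}z_j,\qquad 1\le q_i\le N,\quad |n_{ij}|\le N,
\]
with $q_i$ and $n_{ij}$ integers. Among the blocks avoiding $S$, keep those with the most common $k$-tuple of denominators $q_i$. At least $M/(2N^k)$ blocks are kept. On the new cube $\{0,1\}^V$, the function $w(L(x))$ takes at most $(2N^k|V|+1)^r=\exp(O(\ell^{5/4}))$ values. Add $w$ to $W$ and repeat.

The process stops after at most $k$ rounds, with $M\gg b/N^{k^2}$. In particular $D\le M/N^3$, so (2) and (3) hold. Let $U$ be the annihilator of $W$. The count of cosets in (4) holds by construction. It remains to show that $\rho(f)\le N^{O(1)}/b$ if $Q(u)\ne0$ for some $u\in U$.

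\textbf{Step 3: Decoupling.} A linear form whose coefficients include $N$ disjoint $N$-dissociated $r$-tuples has concentration at most $b^{-2}$. Indeed, by Lemmas \ref{lem:weyl}(a) and \ref{lem:tree} with $d=1$, its concentration is at most $\P(\sum_jY_jz_j=0)$ for one such tuple $(z_j)$, where the $Y_j$ are copies of $Y(N/4)$. This is at most $(C/\sqrt N)^r+re^{-cN}\le b^{-2}$.

Let $\langle y,z\rangle=Q(y+z)-Q(y)-Q(z)$. The form $w_0=\langle u,\cdot\rangle$ does not vanish at $u$, so $w_0\notin W$. Since the process stopped, there is a set $X'\subseteq V$ made of $N$ disjoint $r$-tuples that are $N$-dissociated for $w_0$. Let $X$ consist of the vertices of $V$ neither in nor adjacent to $X'$. Then $|V\setminus X|\le rN(D+1)\le M/4$. So for every $w\notin W$, the set $X$ contains $N$ disjoint $r$-tuples that are $N$-dissociated for $w$.

Fix the variables outside $X\cup X'$. Let $x$ be a vector of random signs on $X$, and let $y,y'$ be independent ones on $X'$. As in \cite{CTV}, Cauchy--Schwarz gives
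\[
\P(f(x,y)=z)^2\le\P(f(x,y)=f(x,y')).
\]
There are no edges between $X$ and $X'$, so the difference $f(x,y)-f(x,y')$ is $w(L(x))$ plus a function of $(y,y')$, where $w=\langle\cdot,L(y)-L(y')\rangle$. If $w\in W$, then $w(u)=w_0(L(y))-w_0(L(y'))$ vanishes, which has probability at most $b^{-2}$. If $w\notin W$, the difference vanishes with conditional probability at most $b^{-2}$. Hence $\rho(f)\le2/b$. \qed

\subsection{The proof of Lemma \ref{lem:leave}}
Put $D=M/N^3$ and $\bar x_i=x_i-\frac12$. Changing coefficients by integers does not affect $e(g)$ on $\Z^V$, so we may write
\[
g(x)=\sum_{i<j}g_{ij}\bar x_i\bar x_j+\sum_ig_ix_i+g_0,\qquad g_{ji}=g_{ij},\quad |g_{ij}|\le\tfrac12 .
\]
Call $i$ \emph{heavy} if $\sum_jg_{ij}^2>N^2/M$. Call it \emph{steep} if it is not heavy and $\|g_i\|>N^4/\sqrt M$. If $i$ is not heavy, Hoeffding's inequality gives, for any $I\subseteq V$,
\begin{equation}\label{eq:hoeff}
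\P\Big(\Big|\sum_{j\in I}g_{ij}\bar x_j\Big|>N^2/\sqrt M\Big)\le2e^{-2N^2}.
\end{equation}
In the first two cases below we show that $|\E e(g(x+v))|\le2N^{-K}$ for every fixed $v\in\Z^V$ with at most $kK$ nonzero coordinates, which is enough.

\textbf{Case 1: At least $M/N$ vertices are heavy.} By considering a random partition, we find $V=X\cup X'$ such that at least $M/(4N)$ vertices $i\in X$ satisfy
\[
\sigma_i:=\sum_{j\in X'}g_{ij}^2\ge N^2/(2M).
\]
Let $Z_i=\sum_{j\in X'}g_{ij}(x_j-x_j')$, where $x'$ is an independent copy of $x$. The shift $v$ does not change the quadratic terms, so Cauchy--Schwarz and Finner's inequality give
\[
|\E e(g(x+v))|^2\le\E\prod_{i\in X}|\cos\pi Z_i|\le\prod_{i\in X}\big(\E|\cos\pi Z_i|^D\big)^{1/D}.
\]
We have $\E\cos2\pi Z_i=\prod_{j\in X'}\cos^2\pi g_{ij}\le e^{-\sigma_i}$, so $\E\|Z_i\|^2\gg\min(\sigma_i,1)$. Also $\E\|Z_i\|^4\ll\min(\sigma_i,1)^2$. By the Paley--Zygmund inequality, each of the chosen vertices has $\|Z_i\|^2\ge cN^2/M$ with probability at least $c$. Since $DN^2/M\le1$, its factor is at most $\exp(-cN^2/M)$. The product is at most $e^{-cN}\le N^{-2K}$.

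\textbf{Case 2: At least $2M/N$ vertices are steep.} Choose $\lceil M/N\rceil$ of them that are neither in nor adjacent to the support of $v$. A random subset $X$ of these of size $\lceil M/N^3\rceil$ has $\E\sum_{i,j\in X}g_{ij}^2\ll N^{-3}$. Fix an $X$ satisfying this bound, and condition on the variables outside it. Then
\[
g(x+v)=q(x)+\sum_{i\in X}\alpha_ix_i+\text{const},\qquad q=\sum_{\substack{i<j\\ i,j\in X}}g_{ij}\bar x_i\bar x_j,\quad \alpha_i=g_i+\sum_{j\notin X}g_{ij}\bar x_j .
\]
By \eqref{eq:hoeff}, all $i\in X$ have $\|\alpha_i\|\ge N^4/(2\sqrt M)$, except with probability at most $e^{-N}$.

Replace $e(q)$ by its Taylor polynomial of degree $K-1$ in $q$. Bonami's inequality $\|q\|_K\le K\|q\|_2$ (see \cite[Chapter 9]{OD}) bounds the expected error by $(CN^{-3/2})^K\le N^{-K}$. The Taylor polynomial is a sum of $M^{O(K)}$ monomials in the $\bar x_i$, each with bounded coefficient and at most $2K$ variables. Multiply such a monomial by $e(\sum\alpha_ix_i)$ and take the expectation. Every variable not in the monomial contributes a factor of modulus $|\cos\pi\alpha_i|\le\exp(-cN^8/M)$. The total is therefore at most $M^{O(K)}e^{-cN^5}\le e^{-N}$.

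\textbf{Case 3: Fewer than $3M/N$ vertices are heavy or steep.} By \eqref{eq:hoeff}, except with probability $e^{-N}$, every other vertex satisfies
\[
\|\partial_ig(x)\|=\Big\|g_i+\sum_jg_{ij}\bar x_j\Big\|\le2N^4/\sqrt M .
\]
Assume this holds. Call a step \emph{good} if its block contains no heavy or steep vertex and has no edge to the block of another step. If $v_l$ is good and $l\notin S$, then
\[
g(x+v_S+v_l)-g(x+v_S)=\delta_l:=\sum_i(v_l)_i\,\partial_ig(x),
\]
and $\|\delta_l\|\le2k/N$. So the sum $\sum_S(-1)^{|S|}e(g(x+v_S))$ has a factor $1-e(\delta_l)$ for each good step. If at least $K/2$ steps are good, its modulus is at most $2^K(4\pi k/N)^{K/2}$.

The probability that at least $K/4$ steps meet a heavy or steep vertex is at most $2^K(3/N)^{K/4}$. If at least $K/4$ steps have an edge to another step, these adjacencies contain a forest on $[K]$ with $j=\lceil K/8\rceil$ edges. Each block is adjacent to at most $kD$ blocks, so this has probability at most $(K^2kD/M)^j\le N^{-K/4}$. In all exceptional cases we bound the sum by $2^K$. Adding up proves the lemma. \qed

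\subsection{The proof of Lemma \ref{lem:count}}
The leading form $q$ has rank at least $2$. Its Gram determinant on a pair of vectors is thus a nonzero polynomial, of degree at most $2$ in each coordinate, and so is nonzero at some pair in $\{0,1,2\}^k$. After a unimodular change of variables with bounded coefficients, we may assume that the restriction $q_0$ of $q$ to the first two coordinates is nondegenerate. Completing the square gives
\[
F(s,t')=q_0(s-s_0(t'))+\delta(t'),\qquad s\in\Z^2,\ t'\in\Z^{k-2}.
\]

First consider the $t'$ with $\delta(t')=0$. If $q$ has rank $2$, then $q_0$ has no nontrivial zero over $\F$, so each such $t'$ gives at most one $s$. If the rank is larger, then $\delta$ is a nonzero polynomial. There are then $O(B^{k-3})$ such $t'$, each giving $O(B)$ values of $s$.

If $\delta(t')\ne0$, then $s$ lies on a smooth central conic. We may assume that this conic has five integer points of size $O(B)$. They determine it, so by Cramer's rule it has integer coefficients of size $B^{O(1)}$. Completing squares maps its integer points injectively to solutions of $X^2-aY^2=a'$, where $aa'\ne0$ and all quantities are integers of size $B^{O(1)}$. If $a$ is a square, there are $O(\tau(|a'|))$ solutions. Otherwise $X+Y\sqrt a$ generates one of at most $\tau(|a'|)$ ideals of norm $|a'|$ in the integers of $\Q(\sqrt a)$. Each ideal has $O(\log B)$ generators of this size. The divisor bound completes the proof. \qed

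\section{The Proof of Theorem \ref{thm:high}}\label{sec:high}

We first prove Lemma \ref{lem:cert}, then construct a certificate in each degree, and finally use the hypothesis of the theorem to find a tree. Constants may depend on $d$ and on the certificate. Put $\beta=2^{-d}$ and $r=r_d$. The main estimate is uniform in the size of the coefficients.

\begin{lemma}\label{lem:box}
If $P$ is a certificate and $M$ is an integer array with $P(M)\ne0$, then
\[
\int_0^1\psi_\lambda(\theta M)^\beta\,d\theta\ll\lambda^{-d/2}.
\]
\end{lemma}

\subsection{The proof of Lemma \ref{lem:cert} from Lemma \ref{lem:box}}
Express the coefficients of $f$ in a $\Q$-basis of their span. Replace the basis elements by integers, chosen so that $P$ stays nonzero on the finitely many leaves, and clear denominators. This is a $\Q$-linear operation, so it does not decrease $\rho(f)$. We may therefore assume that $f$ has integer coefficients.

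Split the variables at random into $X_1,\dots,X_d$. A given leaf lies in $X_1\times\dots\times X_d$ with probability $d^{-dm}$. By averaging and pruning, for some partition the corresponding subarray of $T_f$ has a $b'$-tree with $b'\gg b$ and $P\ne0$ on every leaf. Lemmas \ref{lem:weyl}(b) and \ref{lem:tree} and AM--GM bound $\rho(f)$ by $\max_M\int_0^1\psi_{b'/4}(\theta M)^\beta d\theta$, where $M$ runs over the leaves. \qed

\subsection{The proof of Lemma \ref{lem:box}}
We show that many translates of each level set of the bias are disjoint. This is a $p$-adic version of the repulsion arguments of Bentkus and G\"otze \cite{BG} and Rydin Myerson \cite{RM}.

We may assume that $\lambda$ is large and, by rescaling $\theta$, that the $D=m^d$ entries of $M$ have no common factor. Let $H$ be their largest absolute value, and put
\[
Z=\log(3\min\{H,\lambda\}),\qquad S_\delta=\{\theta\in\R/\Z:\psi_\lambda(\theta M)>\delta\}.
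\]
For an array, $\|\cdot\|$ denotes the largest distance from an entry to $\Z$.

\textbf{Step 1: A model of small height.} Let $N=\lceil\lambda^{5d/\beta}\rceil$. We find an integer array $M'$ with $P(M')\neq0$ and $\log|P(M')|\ll Z$, such that for every real $x$ there is a $\theta_x$ with
\begin{equation}\label{eq:model}
\|\theta_xM-xM'\|\ll N^{-1/3}.
\end{equation}
If $H\le\lambda$, take $M'=M$. Otherwise, consider the subspace of $\R^D$ orthogonal to all integer vectors $n\in[-N,N]^D$ with $n\cdot M=0$. By Cramer's rule it has an integer basis with entries $O(N^D)$. It contains $M$, so $P$ does not vanish identically on it. Hence $P(M')\ne0$ for some combination $M'$ of the basis vectors with coefficients in $\{0,\dots,\deg P\}$.

The function $F(y)=\prod_{i=1}^D\cos^{2N}\pi y_i$ has nonnegative Fourier coefficients supported in $[-N,N]^D$, and $\hat F(0)\ge(2N+1)^{-D}$. By the choice of $M'$,
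\[
\int_0^1F(\theta M-xM')\,d\theta=\sum_{n\cdot M=0}\hat F(n)\ge(2N+1)^{-D}.
\]
So some $\theta$ has $\|\theta M-xM'\|\ll\sqrt{(\log N)/N}$, which proves \eqref{eq:model}.

\textbf{Step 2: Repulsion.} We claim that for $\lambda^{-d/(2\beta)}\le\delta\le1$,
\begin{equation}\label{eq:level}
|S_\delta|\ll(\delta^{-2/r}+Z)^{3d}\lambda^{-d/2}.
\end{equation}
Let $p_0=C(\delta^{-2/r}+Z)$. The product of the primes in $[p_0,2p_0]$ is at least $e^{cp_0}>|P(M')|$, so one of them, $p$, does not divide $P(M')$. Put $\mu=\lambda/2$, and let $s$ be the largest integer with $p^{s+2}\le\sqrt\mu$. If $s<0$, then \eqref{eq:level} is trivial.

Let $x$ be a non-integer multiple of $p^{-(ds+1)}$. There are powers $q_1,\dots,q_d\le p^s$ of $p$ with $q_1\cdots q_dx=a/p$ and $p\nmid a$. By Lemma \ref{lem:bias}(a) and (b),
\[
\psi_\mu(xM')\le\psi_{p^4}(aM'/p)\le2p^{-r}\le\delta^2/2 .
\]
The middle step uses the definition of a certificate, and the fact that $Y(p^4)$ is within total variation $pe^{-8p^2}$ of uniform modulo $p$.

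Changing the entries of an array by at most $\epsilon$ changes $\psi_\mu$ by $O(\lambda^{d/2}\epsilon)$. So \eqref{eq:model} gives $\psi_\mu((\theta_x-\theta_{x'})M)\le\delta^2$ for distinct multiples $x,x'\in[0,1)$ of $p^{-(ds+1)}$. By Lemma \ref{lem:bias}(c), the difference $\theta_x-\theta_{x'}$ is not a difference of two elements of $S_\delta$. The $p^{ds+1}$ sets $S_\delta+\theta_x$ are therefore disjoint. Since $p^{s+3}>\sqrt\mu$, this proves \eqref{eq:level}.

\textbf{Step 3: Very large values.} With $\delta_0=Z^{-r/2}$, we claim that $|S_{\delta_0}|\ll\lambda^{-d/2}$. We use Vinogradov's lemma \cite[Lemma 3.2]{GT}. It states that if $0<\sigma<1/2$, $\epsilon\le\sigma/4$, and $\|\alpha t\|\le\epsilon$ for at least $\sigma L$ integers $t\in[1,L]$, then $\|q\alpha\|\ll\sigma^{-O(1)}\epsilon/L$ for some positive integer $q\ll\sigma^{-O(1)}$.

Let $\theta\in S_{\delta_0}$ and let $a$ be an entry of $M$. By Lemma \ref{lem:bias}(a) and \eqref{eq:star},
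\[
\E\exp(-\lambda\omega(\theta aY_2\cdots Y_d))>\delta_0
\]
for independent copies $Y_j$ of $Y(\lambda)$. Thus $\|\theta aY_2\cdots Y_d\|\ll Z\lambda^{-1/2}$ with probability at least $\delta_0/2$. Take $L=\lceil C\sqrt\lambda/\delta_0\rceil$. By Chebyshev's inequality and \eqref{eq:pmf}, the bound $\|\theta at_2\cdots t_d\|\ll Z\lambda^{-1/2}$ holds for a proportion $\gg Z^{-C}$ of the integer points of $[1,L]^{d-1}$.

Apply Vinogradov's lemma in $t_d$, for each choice of the other variables for which a proportion $\gg Z^{-C}$ of the $t_d$ work, and keep the most common $q$. This removes one variable and gains a factor $\ll Z^C/L$. Repeat for the other variables, and then multiply together the denominators for the $D$ entries. We obtain $q\ll Z^C$ with $\|q\theta M\|\le\eta$, where $\eta\ll Z^C\lambda^{-d/2}$.

If $\|\theta M\|\le\eta$, then $\theta$ is within $\eta/H$ of some $j/H$, and $\|ja/H\|\le2\eta$ for every entry $a$. The orders of the entries in $\Z/H\Z$ have least common multiple $H$, so one of them is at least $H^{1/D}$. The set of such $\theta$ thus has measure at most $2\eta(4\eta+H^{-1/D})$. Multiplication by $q$ preserves measure, so summing over $q$ gives
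\[
|S_{\delta_0}|\ll Z^C\lambda^{-d/2}\big(\lambda^{-d/2}+H^{-1/D}\big)\ll\lambda^{-d/2},
\]
by the definition of $Z$.

To finish, the integral in the lemma equals $\int_0^1\beta\delta^{\beta-1}|S_\delta|\,d\delta$. The range $\delta\le\lambda^{-d/(2\beta)}$ contributes at most $\lambda^{-d/2}$. From there up to $\delta_0$, the bound \eqref{eq:level} gives $|S_\delta|\ll\delta^{-\beta/2}\lambda^{-d/2}$, since $6d/r=\beta/2$. Step 3 covers $\delta\ge\delta_0$. \qed

\subsection{Constructing a certificate}
The \emph{partition rank} of an array is the least number of terms needed to write its form as a sum of products of two multilinear forms, in complementary nonempty sets of the $d$ arguments. A \emph{transversal} of an $m\times\dots\times m$ array is a product of $m$ entries that uses each index in each direction exactly once. The next lemma, and the way we expand its polynomial below, follow the approach of Draisma and Karam \cite{DK} to subtensors of high partition rank.

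\begin{lemma}\label{lem:poly}
For every $r'$ there are an $m$ and a nonzero integer combination $P$ of transversals that vanishes on all arrays of partition rank at most $r'$, over every field.
\end{lemma}

\begin{proof}
Take a sum of $w\le2^dr'$ products with indeterminate coefficients, using $r'$ products for each way of splitting the arguments. Substitute it into the $(m!)^{d-1}$ transversals. A monomial of the result is specified by assigning each of the $dm$ indices to one of the $w$ products, and then grouping the indices within each of its two factors. A product that receives $m_l$ indices in each direction allows $(m_l!)^{d-2}$ groupings. So at most $w^{dm}(m!)^{d-2}$ monomials occur. When $m!>w^{dm}$, there is an integer linear dependence.
\end{proof}

Mili\'cevi\'c \cite[Theorem 3]{Mil} proved that a $d$-linear form over $\Z/p\Z$ with $\E e(M(z_1,\dots,z_d)/p)\ge p^{-r}$ has partition rank bounded in terms of $d$ and $r$ alone. Taking $r'$ to be this bound makes $P$ a certificate.

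\begin{remark}\label{rem:sharp}
Given $k$, apply Lemma \ref{lem:poly} with $r'=2^dk$. A sum of $k$ products has a polarization of partition rank at most $r'$. On the other hand, $P$ is nonzero at a random array of signs with probability at least $2^{-m}$. So there is a multilinear form $f$ of degree $d$ with coefficients $\pm1$ such that $P$ is nonzero on a positive proportion of the subarrays of $T_f$. It is at distance $\Omega(n^d)$ from all sums of $k$ products. Being integer valued with variance $\binom nd$, it has $\rho(f)\gg n^{-d/2}$. Thus the bound in Theorem \ref{thm:high} is optimal.
\end{remark}

\subsection{Finding a tree}
Fix the certificate $P$ just constructed. Permuting indices, assume that it contains the product of the diagonal entries. Let $P_j$ be the coefficient in $P$ of the product of the last $m-j$ diagonal entries. Then $P_j$ is a combination of transversals of the leading $j\times\dots\times j$ subarray, $P_m=P$, and $P_0$ is a nonzero constant.

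We prove the theorem with $k=(d+2)^d(m!)^{d-1}$. Assume that $b$ is an integer, and write $T=T_f$. Give each $i\in[n]$ an independent uniform label in $[b]$ and an independent sign $\eta_i$. Let $v_s=\sum\eta_ie_i$, summed over the $i$ with label $s$.

A \emph{frame} $\sigma$ of size $j$ is a list of $dj$ distinct labels, $j$ for each direction. Evaluating $T$ on the corresponding vectors $v_s$ gives a $j\times\dots\times j$ array $M_\sigma$. Let $\pi_j=\P(P_j(M_\sigma)\ne0)$, which by symmetry does not depend on $\sigma$. We show that
\begin{equation}\label{eq:pi}
\pi_j\ge c\,(\pi_{j-1}-O(1/b)).
\end{equation}

Let $\sigma$ have size $j-1$, with $P_{j-1}(M_\sigma)\ne0$, and adjoin a $j$th vector $y_a$ in each direction $a$. The value of $P_j$ on the enlarged array is
\[
P_{j-1}(M_\sigma)\cdot(T-T_\sigma)(y_1,\dots,y_d),
\]
where $T_\sigma$ collects the transversals that omit the last diagonal entry. Each of these splits the $y_a$ among at least two factors, so $T_\sigma$ has partition rank at most $(m!)^{d-1}$.

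Let $U_\sigma$ be the set of indices whose label is in $\sigma$. Call a tuple of distinct indices outside $U_\sigma$ \emph{useful} if $T-T_\sigma$ is nonzero there. Call $\sigma$ \emph{stuck} if $P_{j-1}(M_\sigma)\ne0$ and there are fewer than $bn^{d-1}/(2d+2)$ useful tuples.

There cannot be $d+1$ stuck frames with disjoint labels. If there were, their sets $U_\sigma$ and the remaining indices would partition $[n]$ into $d+2$ parts, and $[n]^d$ into $(d+2)^d$ product cells. Each cell avoids one of the sets $U_\sigma$; use the corresponding $T_\sigma$ on that cell. This gives an array $T^*$ of partition rank at most $k$, which agrees with $T$ on all but $bn^{d-1}/2$ tuples of distinct indices. Then $T^*(x,\dots,x)/d!$ is a sum of $k$ products within distance $bn^{d-1}/2+O(n^{d-1})$ of $f$, contrary to hypothesis. Since there are $\gg b$ frames with disjoint labels, symmetry shows that a given frame is stuck with probability $O(1/b)$.

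Now condition on the vectors of a frame $\sigma$ that has $P_{j-1}(M_\sigma)\ne0$ and is not stuck. The indices outside $U_\sigma$ have independent uniform labels among the remaining ones. Divide those labels into $d$ nearly equal classes, choose a label $s_a$ in class $a$, and reveal the class of each index. A useful tuple has its $a$th index in class $a$ for all $a$ with probability at least $(2d)^{-d}$. So with probability $\gg1$, at least $cbn^{d-1}$ useful tuples have this property.

The supports of $v_{s_1},\dots,v_{s_d}$ are now independent random sets. Each contains every index of its class independently, with probability at least $1/b$. At least $cb/2$ indices are the first index of $cbn^{d-2}/2$ or more of our tuples, and the support of $v_{s_1}$ contains one of them with probability $\gg1$. Continuing through the directions, the product of the supports contains a useful tuple with probability $\gg1$. In that case $(T-T_\sigma)(v_{s_1},\dots,v_{s_d})$ is a nonzero multilinear form in the signs, so it is nonzero with probability at least $2^{-d}$. This proves \eqref{eq:pi}. As $\pi_0=1$, we conclude that $\pi_m\ge\kappa$ for some $\kappa=\kappa(d)>0$.

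Choose $db'$ disjoint $m$-tuples of labels, where $b'=\lfloor b/(dm)\rfloor$, and assign $b'$ of them to each direction. Let $\Phi$ be the proportion of the $(b')^d$ resulting frames with $P(M_\sigma)\ne0$. Fix the labels so that the expectation of $\Phi$ over the signs is at least $\kappa$. Changing the signs belonging to one tuple changes $\Phi$ by at most $1/b'$. By the bounded differences inequality, $\Phi\ge\kappa/2$ except with probability $e^{-cb}$.

Finally, let $\zeta\in\{-1,1\}^b$ be uniform and independent of the signs $\eta_i$. Then $\sum_s\zeta_sv_s$ is uniform on $\{-1,1\}^n$. Given the $\eta_i$, the value $f(\sum_s\zeta_sv_s)$ is a polynomial in $\zeta$ whose array has entries $T(v_{s_1},\dots,v_{s_d})$ at distinct labels. When $\Phi\ge\kappa/2$, pruning gives a proper tree with branching $\gg b$ on whose leaves $P\neq0$. By Lemma \ref{lem:cert}, $\rho(f)\ll b^{-d/2}+e^{-cb}$. \qed

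\section{Extensions and Conjectures}

\subsection{Quadratics of small rank}
For $d=2$, Theorem \ref{thm:high} removes the factor $\Lambda(b)^C$ from Theorem \ref{thm:quad} once $f$ is far from all forms of some bounded rank. We have not tried to minimize this rank. By Remark \ref{rem:log} it is at least four, and the classical count of integer points on quadrics suggests that four is correct.

\begin{conjecture}
If a quadratic polynomial $f$ is at distance at least $bn$ from every quadratic form of rank at most four, then $\rho(f)=O(1/b)$.
\end{conjecture}

We also do not know whether, over $\C$, the factor $\Lambda(b)^C$ in Theorem \ref{thm:quad} can be replaced by a power of $\log b$.

\subsection{Higher degrees}
There is a second way to repair Conjecture \ref{conj:costello} for $d\ge3$, which keeps the hypothesis and weakens the bound. It is conjectured in \cite{JKSW} that polynomials far from factoring have concentration at most $n^{-c}$ for some $c>1/2$, perhaps for every $c<1$. We have not proved this for $d\ge3$. Theorem \ref{thm:high} reduces it to polynomials close to a sum of boundedly many products. To treat these by our method, one would need a version of Lemma \ref{lem:leave} in which $g$ may contain dense factors of degree two or more.

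\end{document}
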